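\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Div}{div}
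\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Global $+$-regularity and pseudo-rationality of local models in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local models of Shimura varieties with parahoric level structure are globally $+$-regular. In particular, their local rings are splinters and are pseudo-rational. This confirms a conjecture of Fakhruddin, Haines, Louren\c{c}o and Richarz for all of the models they construct, including those attached to wildly ramified groups and to non-minuscule coweights. At Iwahori level we show that the models are Gorenstein, Fano and BCM-regular, and that they form log canonical pairs with their special fibers. As an application, parahoric integral models of Shimura varieties of abelian type have pseudo-rational singularities at odd primes.
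\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The singularities of a family over a discrete valuation ring are often controlled by its special fiber. For instance, if that fiber is $F$-rational, then the total space is pseudo-rational along it, even in mixed characteristic \cite{MS}. The reduction of a Shimura variety at a bad prime, however, usually has many components, so this criterion does not apply. In this article we show that the total space nevertheless has very mild singularities.

More precisely, let $G$ be a connected reductive group over a finite extension $F$ of $\bQ_p$. Let $\cG$ be a parahoric model of $G$, and let $\mu$ be a conjugacy class of geometric coweights with reflex field $E$. We assume throughout that
\[
(\ast)\qquad p>2,\ \text{ or }\ G_{\mathrm{ad}}\otimes_F\breve F\ \text{ has no odd unitary factor}.
\]
Under this hypothesis, Fakhruddin, Haines, Louren\c{c}o and Richarz \cite{FHLR} construct a \emph{local model} $M_{\cG,\mu}$. It is a flat projective $\cO_E$-scheme that degenerates a Schubert variety in the affine Grassmannian of $G$ to a union of Schubert varieties in an affine flag variety. Their construction extends those of Pappas--Zhu \cite{PZ} and Levin \cite{Lev}. For minuscule $\mu$ it gives the model predicted by Scholze--Weinstein, see \cite{AGLR}.

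A good deal is known about these schemes. They are normal with reduced special fiber \cite{Gor,Zhu,PZ,Lev,FHLR,GL}, and they are Cohen--Macaulay \cite{HR,FHLR,HSY}. Their equal characteristic analogs are $F$-rational, and hence pseudo-rational \cite{FHLR}. The proof of this last fact uses the Frobenius of the total space, and pseudo-rationality in mixed characteristic is stated as a conjecture in \cite{FHLR}. The conjecture follows from \cite{MS} when the special fiber is irreducible. There is also a deformation theorem for perfectoid purity \cite{BMP24} that allows reducible fibers, but it requires the total space to be a complete intersection.

We prove the conjecture in a stronger, global form. Recall from \cite{BMP23} that a normal integral scheme $X$ is \emph{globally $+$-regular} if $\cO_X\to f_*\cO_Y$ splits for every finite surjection $f\colon Y\to X$.

\begin{thmA}[Theorem \ref{thm.main}]
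The local model $M_{\cG,\mu}$ is globally $+$-regular. More precisely, if $\varpi$ is a uniformizer of $\cO_E$, then $(M_{\cG,\mu},c\Div\varpi)$ is globally $+$-regular for every rational $0\le c<1$. In particular, all local rings of $M_{\cG,\mu}$ are splinters and are pseudo-rational.
\end{thmA}

The same holds after any finite extension of $E$. Our argument does not use that local models are Cohen--Macaulay, so it gives another proof of that fact. We deduce Theorem A from the case of Iwahori level, where we can say more.

\begin{thmB}[Theorem \ref{thm.iwahori}]
Suppose that $\cG$ is an Iwahori model. Let $M$ be the base change of $M_{\cG,\mu}$ to the ring of integers of a finite extension of $\breve E$, and let $M_k$ be its special fiber. Then $M$ is Gorenstein and $-K_M$ is ample. For every rational $0\le c<1$, the completion of $(M,cM_k)$ at any point of $M_k$ is perfectoid BCM-regular. Consequently $M$ is canonical and $(M,M_k)$ is log canonical.
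\end{thmB}

Local models describe the singularities of integral models of Shimura varieties, and so we obtain the following.

\begin{thmC}[Corollary \ref{cor.shimura}]
Let $p>2$. The parahoric integral models of Shimura varieties of abelian type constructed in \cite{KP,KPZ} have pseudo-rational singularities, and their local rings are splinters. At Iwahori level they are Gorenstein and canonical.
\end{thmC}

The idea is to restrict to a single component $D$ of $M_k$. Adjunction for $(M,M_k)$ produces the Schubert variety $D$ together with its whole boundary. This pair is $F$-split, and it becomes $F$-regular once all boundary coefficients are lowered. We construct a Cartier divisor $\Theta$, supported on $M_k$, whose multiplicities differ along any two adjacent components. Subtracting a small multiple of $\Theta$ lowers the whole boundary of the component where $\Theta$ is smallest. The inversion of adjunction of Ma, Schwede, Tucker, Waldron and Witaszek \cite{MSTWW} then applies to that component. Both $\Theta$ and the canonical class of $M$ are found by comparing torus weights on the two fibers.

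Several ingredients have appeared before. The facts about a single Schubert variety in Section \ref{sec.special} go back to \cite{MR,Ram,LRT}, see also \cite{Cas} for the affine case. Cass and Louren\c{c}o \cite{CL} used inversion of adjunction to prove global $+$-regularity of Schubert varieties in characteristic $p$. The structure of $M_k$ in codimension one was studied by Gleason--Louren\c{c}o and by Haines, see \cite{GL}. The canonical class of the generic fiber is computed in \cite{Zhu}. Vertical divisors attached to characters also occur in work of Pappas and Rapoport on $\Gamma_1(p)$-level structures \cite{PR2}.

\section{Definitions and background}\label{sec.background}

In what follows, $\cO$ is a complete discrete valuation ring of mixed characteristic $(0,p)$ with uniformizer $\varpi$ and algebraically closed residue field $k$. We write $X_k$ and $X_\eta$ for the two fibers of an $\cO$-scheme $X$.

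\subsection{Singularities in mixed characteristic}

\begin{definition}\label{def.plus}
Let $X$ be a normal integral scheme, flat and projective over a complete discrete valuation ring with uniformizer $\varpi$. Let $0\le c<1$ be rational. The pair $(X,c\Div\varpi)$ is \emph{globally $+$-regular} if the map
\[
\cO_X\to f_*\cO_Y,\qquad 1\mapsto\varpi^c,
\]
splits whenever $f\colon Y\to X$ is a finite surjection, $Y$ is normal and integral, and $H^0(Y,\cO_Y)$ contains a root $\varpi^c$.
\end{definition}

Such covers are cofinal among all finite covers, so this agrees with the definition in \cite[Section 6]{BMP23}. If it holds, then every local ring of $X$ is a \emph{splinter}, that is, a direct summand of each of its finite extensions. Excellent local splinters of residue characteristic $p$ are Cohen--Macaulay and pseudo-rational by \cite[Section 5]{Bha}, see also \cite[Proposition 6.10]{BMP23}.

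By \emph{BCM-regular} we mean perfectoid BCM-regular in the sense of \cite{MS}. This property of a pair is preserved when the boundary decreases, and it implies that the pair is KLT \cite[Lemma 6.11, Theorem 6.21]{MS}. For a prime divisor $D$ with normalization $D^N$, we write $\Diff_{D^N}(\Delta)$ for the different, so that
\[
(K+D+\Delta)|_{D^N}=K_{D^N}+\Diff_{D^N}(\Delta).
\]
We need the following form of inversion of adjunction.

\begin{theorem}[\cite{MSTWW}]\label{thm.ioa}
Let $(R,\m)$ be an $n$-dimensional complete normal local domain with $F$-finite residue field of characteristic $p$. Let $D$ be a prime divisor whose ideal $I_D$ contains $p$. Let $\Delta\ge0$ be a $\bQ$-divisor not containing $D$ such that $K_R+D+\Delta$ is $\bQ$-Cartier. Assume that $(D^N,\Diff_{D^N}(\Delta))$ is strongly $F$-regular.
\begin{enumerate}[\rm(a)]
\item Choose $K_R$ so that $K_R+D$ is effective and does not contain $D$, and write $\Div f=N(K_R+D+\Delta)$. Let $I_D^+\subseteq R^+$ be a prime over $I_D$. Then multiplication by $f^{1/N}$ induces an injection $H^n_\m(R(K_R))\to H^n_\m(I_D^+)$.
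\item If $K_R$ is $\bQ$-Cartier, then $(R,(1-\delta)(D+\Delta))$ is BCM-regular for every rational $0<\delta\le1$.
\end{enumerate}
\end{theorem}

Indeed, the pair on $D^N$ is BCM-regular by \cite[Corollary 6.23]{MS}, so $(R,D+\Delta)$ is purely BCM-regular by \cite[Theorem A]{MSTWW}. By definition, this means that a certain map which factors through the one in (a) is injective. Part (b) is \cite[Corollary 2.11]{MSTWW}.

\subsection{Affine flag varieties and local models}

Up to extension of the base ring, a local model depends only on the adjoint group. We therefore work in the following situation.

\begin{setting}\label{set.main}
Let $G$ be an adjoint group over $\breve F$ satisfying $(\ast)$. It is quasi-split. Fix a maximal split torus $S$ with centralizer $T$, and let $I$ be the absolute Galois group of $\breve F$. The group of coinvariants $X_*(T)_I$ is torsion-free. Averaging identifies it with a lattice in $X_*(S)_\bQ$, and we write $\bar\nu$ for the class of $\nu\in X_*(T)$.

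Let $W=X_*(T)_I\rtimes W_0$ be the Iwahori--Weyl group. We denote translations by $t^\lambda$ and the linear part of $w\in W$ by $\bar w\in W_0$. Fix an alcove $\mathbf a$. It determines the simple reflections $\mathbb S$ of the affine Weyl group $W_{\mathrm{af}}\subseteq W$, a length function $\ell$ and a Bruhat order.

Represent $\mu$ by a coweight of $T$ that is dominant for a Borel subgroup defined over $\breve F$. The translations $t^\lambda$ with $\lambda\in W_0\bar\mu$ have a common length $d$. They lie in one coset $W^\circ=\tau W_{\mathrm{af}}$, where $\ell(\tau)=0$. Put
\[
\Adm(\mu)=\{w\in W^\circ\mid w\le t^\lambda\text{ for some }\lambda\in W_0\bar\mu\}.
\]
Finally, let $\cO$ be the ring of integers of a finite extension of $\breve E$. Let $M$ be the base change to $\cO$ of the local model for $\mu$ and the Iwahori group of $\mathbf a$.
\end{setting}

The construction of \cite{FHLR} provides a reductive group over $k(\!(t)\!)$ with the same maximal split torus, apartment and Iwahori--Weyl group. For $w\in W^\circ$, let $X_w$ be the seminormalization of the corresponding Schubert variety in its affine flag variety. We use the following results of \cite[Section 4]{FHLR}. In the tame case see also \cite{PR}.

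\begin{enumerate}[(F1)]
\item Each $X_w$ is normal and projective of dimension $\ell(w)$. For $v\le w$, the maps $X_v\to X_w$ are closed immersions, and their images are compatibly $F$-split. In particular, intersections of unions of them are reduced. The complement of $\partial X_w=\bigcup_{v<w}X_v$ in $X_w$ is an affine space containing an $S$-fixed point $x_w$. We put $\Fl=\varinjlim_w X_w$.
\item A reduced expression $w=\tau s_1\cdots s_n$ gives a Demazure resolution $Z_n\to X_w$. Here $Z_0$ is a point, and $Z_i\to Z_{i-1}$ is the usual $\mathbb P^1$-bundle with a section $\sigma_i$ that is compatible with the maps to $\Fl$. The pullbacks of the $\sigma_i$ form a simple normal crossing divisor $\partial Z_n$, whose $n$ components meet in one point over $x_\tau$. This divisor maps into $\partial X_w$, and its complement maps isomorphically onto $X_w\setminus\partial X_w$.
\item For any integers $(d_s)_{s\in\mathbb S}$ there is a line bundle on $\Fl$ of degree $d_s$ on each curve $X_{\tau s}$. It is ample on every $X_w$ if all $d_s$ are positive.
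\end{enumerate}
We write $\cL_\rho$ for the line bundle with all degrees equal to one. Next we list what we need about local models, see \cite[Section 5]{FHLR} and also \cite{PZ,AGLR}.

\begin{enumerate}[(M1)]
\item The scheme $M$ is flat and projective over $\cO$, and the split torus $S_\cO$ acts on it. The fiber $M_\eta$ is the Schubert variety of $\mu$ in the affine Grassmannian of $G$. The fiber $M_k$ is the reduced scheme $\bigcup_{w\in\Adm(\mu)}X_w$. Both identifications are $S$-equivariant.
\item Suppose that $G$ splits over $\cO[1/p]$, and let $\nu\in X_*(T)$ be conjugate to $\mu$. Then the $T$-fixed point $y_\nu\in M_\eta$ defined by $\nu$ specializes to $x_{t^{\bar\nu}}$.
\item Local models are compatible with products of groups. For a facet in the closure of $\mathbf a$, the corresponding local model $M'$ over $\cO$ is normal, flat and projective, and there is a morphism $M\to M'$ that is an isomorphism on generic fibers.
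\end{enumerate}
By (M1), the scheme $M$ has a normal generic fiber and a reduced special fiber, so it is normal. It has relative dimension $d$, and $H^0(M,\cO_M)=\cO$. When $\mu$ is not minuscule the construction involves auxiliary choices, and our results hold for each of them.

\section{Inversion of adjunction along one component}\label{sec.criterion}

In this section we prove a criterion that involves no group theory. Let $X$ be a normal integral scheme, flat and projective over $\cO$ of relative dimension $d\ge1$. Assume that $H^0(X,\cO_X)=\cO$ and that $X_k$ is reduced.

The first lemma is a case of the global inversion of adjunction in \cite[Section 7]{BMP23}. We include a derivation from Theorem \ref{thm.ioa}.

\begin{lemma}\label{lem.global}
Let $D$ be a normal component of $X_k$, and let $0\le c<1$ be rational. Let $\Delta\ge c(X_k-D)$ be a $\bQ$-divisor not containing $D$. Suppose that $-(K_X+D+\Delta)$ is $\bQ$-Cartier and ample, and that $(D,\Diff_D(\Delta))$ is globally $F$-regular. Then $(X,c\Div\varpi)$ is globally $+$-regular.
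\end{lemma}

\begin{proof}
Let $H$ be an ample Cartier multiple of $-(K_X+D+\Delta)$. Let $A$ be the section ring of $(X,H)$, and let $R$ be its completion at the homogeneous maximal ideal. This is a normal domain of dimension $n=d+2$. Let $\widetilde D$ and $\widetilde\Delta$ be the cones over $D$ and $\Delta$ in $\Spec R$. Then $K_R+\widetilde D+\widetilde\Delta$ is $\bQ$-Cartier.

The map from $A$ to the section ring of $(D,H|_D)$ is onto in large degrees. Thus $\widetilde D$ is prime, and its normalization is given by the completed section ring of $D$. The cone is a $\mathbb G_m$-bundle over $X$ away from a locus that has codimension at least two in both $\Spec A$ and the cone over $D$. So the different on $\widetilde D^N$ is the cone over $\Diff_D(\Delta)$. This pair is strongly $F$-regular by \cite[Proposition 5.3]{SS}, and Theorem \ref{thm.ioa}(a) applies.

With $f$ and $N$ as in that theorem, put $g=f^{1/N}\varpi^{-c}$. For $0\neq h\in R(K_R)$ we have, on a suitable finite cover,
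\[
\Div(gh)\ \ge\ \widetilde D+\widetilde\Delta-c\Div\varpi\ \ge\ (1-c)\widetilde D .
\]
Hence multiplication by $g$ defines a map $R(K_R)\otimes_RR^+\to I^+_{\widetilde D}$. The injection of Theorem \ref{thm.ioa}(a) therefore factors as
\[
H^n_\m(R(K_R))\xrightarrow{\ 1\otimes\varpi^c\ }H^n_\m(R(K_R))\otimes_RR^+\xrightarrow{\ g\ }H^n_\m(I^+_{\widetilde D}).
\]
The module on the left is the injective hull of the residue field. It follows that the map $R\to R^+$ with $1\mapsto\varpi^c$ is pure.

Now let $\phi\colon Y\to X$ be a cover as in Definition \ref{def.plus}, and let $A'$ be the section ring of $(Y,\phi^*H)$. It is a finite extension of $A$, so $A'\otimes_AR$ maps to $R^+$. Therefore the map $R\to A'\otimes_AR$ with $1\mapsto\varpi^c$ is pure, and hence split. The image of evaluation at $\varpi^c$ on $\Hom_A(A',A)$ is a homogeneous ideal of $A$, and we have shown that it is the unit ideal. So there is a splitting of degree zero. It sheafifies to the required splitting on $X$.
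\end{proof}

We call two distinct components of $X_k$ \emph{adjacent} if their intersection has dimension $d-1$. For a component $D$, let $\partial D$ be the sum of the prime divisors of $D$ that lie on another component.

\begin{theorem}\label{thm.criterion}
Suppose that $K_X$ is $\bQ$-Cartier and that the following conditions hold.
\begin{enumerate}[\rm(i)]
\item Every component $D$ of $X_k$ is normal and satisfies $\Diff_D(X_k-D)=\partial D$. Moreover, $(D,b\,\partial D)$ is globally $F$-regular for all rational $0\le b<1$.
\item There is a Cartier divisor $\Theta=\sum_Da_DD$ supported on $X_k$ such that $a_D\ne a_{D'}$ whenever $D$ and $D'$ are adjacent.
\end{enumerate}
Let $0\le c<1$ be rational. Then $(\widehat\cO_{X,x},c\Div\varpi)$ is BCM-regular for every $x\in X_k$. If moreover $-K_X$ is ample, then $(X,c\Div\varpi)$ is globally $+$-regular.
\end{theorem}

\begin{proof}
We begin with the global statement. Choose $D$ with $a_D$ minimal, and replace $\Theta$ by $\Theta-a_DX_k$. Then $\Theta$ is effective and does not contain $D$. By (ii), it contains every component adjacent to $D$. So $\Theta|_D$ is an effective Cartier divisor with the same support as $\partial D$.

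Fix a rational number $c'$ with $c<c'<1$, and set
\[
\Delta=X_k-D-\epsilon\Theta
\]
for a small rational $\epsilon>0$. Then $\Delta\ge c'(X_k-D)$, and $K_X+D+\Delta\sim_\bQ K_X-\epsilon\Theta$ is $\bQ$-Cartier. Furthermore,
\begin{equation}\label{eq.different}
0\ \le\ \Diff_D(\Delta)\ =\ \partial D-\epsilon\,\Theta|_D\ \le\ (1-\epsilon)\,\partial D .
\end{equation}
By (i), the pair $(D,\Diff_D(\Delta))$ is globally $F$-regular. If $-K_X$ is ample, then so is $-K_X+\epsilon\Theta$ for small $\epsilon$, and Lemma \ref{lem.global} applies.

For the local statement we may assume that $x$ is not a generic point of $X_k$, since at such a point the local ring is a discrete valuation ring with uniformizer $\varpi$. Choose $D$ with $a_D$ minimal among the components through $x$, and define $\Delta$ as before. The inequalities above then hold in a neighborhood of $x$. Since $D$ is normal, it remains prime in $\widehat\cO_{X,x}$. The completed pair on $D$ is strongly $F$-regular by \eqref{eq.different}. For small $\delta>0$ we have $(1-\delta)(D+\Delta)\ge cX_k$ near $x$. The result now follows from Theorem \ref{thm.ioa}(b).
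\end{proof}

\section{The special fiber at Iwahori level}\label{sec.special}

We return to Setting \ref{set.main} and verify condition (i) of Theorem \ref{thm.criterion}. The first lemma is standard, compare \cite{MR,Ram,LRT}. We give the proof in order to cover all of our flag varieties.

\begin{lemma}\label{lem.schubert}
Let $w\in W^\circ$.
\begin{enumerate}[\rm(a)]
\item We have $\cO(K_{X_w}+\partial X_w)\cong\cL_\rho^{-1}|_{X_w}$.
\item The pair $(X_w,b\,\partial X_w)$ is globally $F$-regular for every rational $0\le b<1$.
\item If $Y$ is a nonempty finite union of the $X_v$, then $\mathbf R\Gamma(Y,\cO_Y)=k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_n\to X_w$ be as in (F2). We claim that $\cO(K_{Z_i}+\partial Z_i)\otimes\cL_\rho$ is trivial for all $i$. This bundle has degree $-2+1+1=0$ on the fibers of $Z_i\to Z_{i-1}$, so it is the pullback of its restriction to $\sigma_i$. By adjunction, that restriction is the corresponding bundle on $Z_{i-1}$. The claim follows by induction. Since $X_w$ is normal, pushing divisors forward gives (a).

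For (b), take $q=p^e$ large, and choose a section of $\cL_\rho^{q-1}$ on $X_w$ that does not vanish at $x_\tau$. By the claim, its pullback defines a map
\[
\theta\colon F^e_*\cO_{Z_n}((q-1)\partial Z_n)\to\cO_{Z_n}.
\]
At the point where the components of $\partial Z_n$ meet, $\theta$ generates the module of all such maps. Those components are the coordinate hyperplanes there, so $\theta(1)$ does not vanish at that point. Thus the constant $\theta(1)$ is nonzero, and a multiple of $\theta$ is a splitting.

The map $Z_n\to X_w$ is an isomorphism over the complement of a set of codimension two. Hence $\cO_{X_w}\to F^e_*\cO_{X_w}((q-1)\partial X_w)$ splits as well. For large $q$ we have $\lceil(q-1)b\rceil+1\le q-1$, and $X_w\setminus\partial X_w$ is regular and affine. So (b) follows from \cite[Theorem 3.9]{SS}.

Part (c) for $Y=X_v$ follows from (b) and the vanishing theorem for nef line bundles on globally $F$-regular varieties \cite{SS}. If $Y$ is reducible, write it as a union of two smaller such schemes. Their intersection is reduced and contains $x_\tau$. We conclude by Mayer--Vietoris and induction on the number of cells.
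\end{proof}

The components of $M_k$ are the varieties $D_\lambda=X_{t^\lambda}$ with $\lambda\in W_0\bar\mu$. We next describe how they meet, compare \cite{GL}.

\begin{lemma}\label{lem.two}
Let $w\in\Adm(\mu)$ have length $d-1$. Then $\bar w$ is a reflection, and there are exactly two $\lambda\in W_0\bar\mu$ with $w\le t^\lambda$.
\end{lemma}

\begin{proof}
We normalize signs so that $t^\lambda$ acts on the apartment as translation by $\lambda$. Choose $\lambda$ with $w<t^\lambda$. Then $w=rt^\lambda$ for an affine reflection $r$ whose wall separates $\mathbf a$ from $\mathbf a+\lambda$. In particular, $\bar w=\bar r$ is a reflection.

Fix $a\in\mathbf a$ and an affine function $\psi$ defining this wall, with $\psi(a)<0<\psi(a+\lambda)$. Then $\bar r\lambda\ne\lambda$. Since $\psi\circ r=-\psi$, we have
\[
\psi(w^{-1}a)=\psi(ra-\lambda)=-\psi(a+\lambda)<0 .
\]
So the wall does not separate $\mathbf a$ from $w^{-1}\mathbf a$. This means that $w<wr=t^{\bar r\lambda}$.

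Conversely, suppose that $w<t^{\lambda'}$ with $\lambda'\in W_0\bar\mu$. Then $w=r't^{\lambda'}$ for an affine reflection $r'$, and $r'r=t^{\lambda'-\lambda}$. The walls of $r$ and $r'$ are therefore parallel, and $\lambda'-\lambda$ is orthogonal to them for a $W_0$-invariant inner product. Since $\lambda'$ and $\lambda$ have the same norm, $\lambda'$ is either $\lambda$ or $\bar r\lambda$.
\end{proof}

\begin{corollary}\label{cor.nodes}
For every component $D=D_\lambda$ we have $\partial D=\partial X_{t^\lambda}$. There is an open set $U\subseteq M_k$, with complement of codimension at least two, such that $M$ is Gorenstein along $U$ and
\[
\omega_{M/\cO}|_{D\cap U}\cong\omega_D(\partial D)|_{D\cap U}\cong\cL_\rho^{-1}|_{D\cap U}
\]
for all $D$. Moreover, $\Diff_D(M_k-D)=\partial D$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma \ref{lem.two}. That lemma also shows that a point of codimension one in $M_k$ lies on at most two components. If it lies on only one, then it is a regular point. Otherwise the two components are regular there and have reduced intersection, by (F1). The local ring is then the fiber product of two discrete valuation rings over their common residue field, that is, a node.

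Thus $M_k$ is Gorenstein in codimension one, and there its dualizing sheaf restricts to $\omega_D(\partial D)$ on each $D$. Because $M_k$ is a Cartier divisor, $M$ is Gorenstein at the same points, and the residue map identifies $\omega_M(M_k)|_{M_k}$ with $\omega_{M_k}$. This gives the first isomorphism and computes the different. The second isomorphism is Lemma \ref{lem.schubert}(a).
\end{proof}

\section{Comparison with the generic fiber}\label{sec.generic}

Our goal in this section is to compute $K_M$ and to construct the divisor $\Theta$. Until Proposition \ref{prop.key} we assume that $G$ is simple over $\breve F$ and that $d\ge1$. Then $W_0$ acts absolutely irreducibly on $X_*(S)_\bQ$, and $|\mathbb S|=\dim S+1$. Let
\[
\kappa(\nu,\nu')=\sum_\beta\langle\beta,\nu\rangle\langle\beta,\nu'\rangle
\]
be the Killing form on $X_*(T)_\bQ$, where $\beta$ runs over the absolute roots. We write $\kappa(\nu)\in X^*(S)_\bQ$ for the restriction of $\kappa(\nu,-)$ to $X_*(S)_\bQ$. Since $\kappa$ is $I$-invariant, we have $\kappa(\nu)=\kappa(\bar\nu)$.

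Let $\cL$ be a line bundle on $\Fl$ with degrees $(d_s)$. On each $X_w$ it has an $S$-linearization, unique up to a character, and we may choose these compatibly. Let $\wt_\cL(w)\in X^*(S)$ be the weight of its fiber at $x_w$. The function $\wt_\cL$ on $W^\circ$ is well defined up to an additive constant.

\begin{lemma}\label{lem.weights}
There is a number $\gamma(\cL)\in\bQ$, linear in $(d_s)$, such that
\[
\wt_\cL(t^\lambda)-\wt_\cL(t^{\lambda'})=\gamma(\cL)\,\kappa(\lambda-\lambda')
\]
for all translations $t^\lambda,t^{\lambda'}\in W^\circ$. Furthermore, there is a line bundle $\cL$ with $\gamma(\cL)=0$ such that $\wt_\cL(w)\ne\wt_\cL(t^\lambda)$ whenever $w,t^\lambda\in W^\circ$ and $\bar w$ is a reflection.
\end{lemma}

\begin{proof}
For $s\in\mathbb S$, let $\mathbb P^1_s$ be the quotient of the corresponding parahoric group by the Iwahori group. The torus $S$ acts on it through a nonzero character $b_s$. Since $s$ exchanges the two fixed points, $\bar sb_s=-b_s$.

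Suppose that $ws>w$, and consider the Demazure resolution of $X_{ws}$ for a word ending in $s$. One fiber of its last projection is the translate of $\mathbb P^1_s$ by $w$, which joins $x_w$ to $x_{ws}$. Another fiber is $X_{\tau s}$, so $\cL$ has degree $d_s$ on all fibers. With a suitable sign for $b_s$, we obtain
\begin{equation}\label{eq.edge}
\wt_\cL(ws)-\wt_\cL(w)=d_s\,\bar wb_s .
\end{equation}
Because $\bar sb_s=-b_s$, this formula also holds when $ws<w$. It shows that $(d_s)$ and the class of $\wt_\cL$ modulo constants determine each other linearly.

Let $y\in W_{\mathrm{af}}$. By \eqref{eq.edge}, the character $z(y)=\wt_\cL(yw)-\bar y\wt_\cL(w)$ does not change when $w$ is replaced by $ws$. It is therefore independent of $w\in W^\circ$, and it satisfies
\[
z(yy')=z(y)+\bar y\,z(y').
\]
So the restriction of $z$ to the translation lattice of $W_{\mathrm{af}}$ is additive and $W_0$-equivariant. By irreducibility, it is a rational multiple $\gamma(\cL)\kappa$ of $\kappa$. This proves the first assertion.

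Now suppose that $\gamma(\cL)=0$. Then $z$ is a cocycle of the finite group $W_0$, so it is a coboundary over $\bQ$. It follows that
\[
\wt_\cL(w)=\bar w\chi+\text{constant}
\]
for a unique $\chi\in X^*(S)_\bQ$. The linear map $(d_s)\mapsto\chi$ is injective on $\ker\gamma\subseteq\bQ^{\mathbb S}$, and this kernel has dimension at least $|\mathbb S|-1=\dim S$. So the map is bijective. We may thus choose integers $d_s$ for which $\gamma(\cL)=0$ and $\chi$ is not fixed by any reflection of $W_0$. The resulting bundle has the required property.
\end{proof}

Up to normalization, $\gamma(\cL)$ is the central charge of $\cL$. The next lemma says that it determines $\cL$ on the generic fiber. Statements of this kind appear in \cite{Zhu} and \cite[Section 5]{FHLR}.

\begin{lemma}\label{lem.lift}
Let $\cL$ be a line bundle on $\Fl$. Then $\cL|_{M_k}$ lifts to a line bundle $\cL_M$ on $M$, and
\[
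\cL_M|_{M_\eta}\sim_\bQ-2\gamma(\cL)\,K_{M_\eta}.
\]
Moreover, the class group $\Cl(M_\eta)$ is torsion-free.
\end{lemma}

\begin{proof}
We have $H^2(M_k,\cO_{M_k})=0$ by Lemma \ref{lem.schubert}(c), so a lift exists by Grothendieck's existence theorem. The same lemma and semicontinuity show that $H^1$ of the structure sheaf vanishes on both fibers. Hence the connected group $S_\cO$ fixes the class of $\cL_M$ in the Picard functor. The automorphisms of $\cL_M$ over elements of $S_\cO$ then form an extension of $S_\cO$ by $\mathbb G_m$. Such an extension is a split torus, so $\cL_M$ can be linearized. Its weights on $M_k$ agree with $\wt_\cL$ up to a constant.

By Hilbert's Theorem 90, $\Cl(M_\eta)$ injects into the class group over any finite Galois extension. We may therefore assume that $G$ splits over $\cO[1/p]$. Let $\mathrm{Gr}_\mu\subseteq M_\eta$ be the open orbit of the positive loop group. It is smooth, and its complement has codimension at least two because all orbits in $M_\eta$ have dimensions of the same parity. It is an iterated affine bundle over the flag variety $Q=G\cdot y_\mu$. Thus
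\[
\Cl(M_\eta)=\Pic(\mathrm{Gr}_\mu)=\Pic(Q),
\]
and this group is torsion-free.

Let $\nu$ be a conjugate of $\mu$. The tangent space of $\mathrm{Gr}_\mu$ at $y_\nu$ contains each root $\beta$ with multiplicity $\max(\langle\beta,\nu\rangle,0)$. So the weight of $S$ on the anticanonical bundle at $y_\nu$ is
\[
\sum_{\langle\beta,\nu\rangle>0}\langle\beta,\nu\rangle\,\beta|_S=\tfrac12\kappa(\nu)=\tfrac12\kappa(\bar\nu).
\]
On the other hand, the weight of $\cL_M$ is constant along the section that extends $y_\nu$. By (M2) and Lemma \ref{lem.weights}, it equals $\gamma(\cL)\kappa(\bar\nu)$ up to a constant independent of $\nu$. Therefore a positive multiple of $\cL_M+2\gamma(\cL)K_{M_\eta}$ restricts to a linearized line bundle $\mathcal N$ on $Q$ with the same weight at every $y_\nu$.

Consider the $T$-stable line in $Q$ that joins $y_\nu$ to $y_{s_\beta\nu}\ne y_\nu$. The weights of $\mathcal N$ at its two ends differ by $\pm(\deg\mathcal N)\,\beta|_S$. Since $T$ is the centralizer of $S$, we have $\beta|_S\ne0$, and so this degree is zero. A line bundle on $Q$ of degree zero on all such lines is trivial. This completes the proof.
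\end{proof}

\begin{proposition}\label{prop.key}
In Setting \ref{set.main}, with $G$ not necessarily simple:
\begin{enumerate}[\rm(a)]
\item the divisor $K_M$ is Cartier and $-K_M$ is ample;
\item there is a Cartier divisor $\Theta$ supported on $M_k$ whose multiplicities along any two adjacent components are different.
\end{enumerate}
\end{proposition}

\begin{proof}
We first treat the case where $G$ is simple and $d\ge1$.

(a) Let $H$ be a lift of $\cL_\rho$ to $M$. It is ample, so $\gamma(\cL_\rho)\ne0$ by Lemma \ref{lem.lift}. Hence $K_{M_\eta}\sim_\bQ-aH|_{M_\eta}$ for some $a\in\bQ$. We claim that $a=1$.

Choose $d-1$ sections of a high power of $H$ on $M_k$ that cut out a curve contained in the open set $U$ of Corollary \ref{cor.nodes}. Lift them to $M$, and let $C$ be their zero scheme. The sections form a regular sequence on $M_k$ along $C_k$, so $C$ is flat over $\cO$. By properness, $C$ lies in the Gorenstein locus of $M$. By Corollary \ref{cor.nodes}, the divisor $K_M+H$ has degree zero on $C_k$. It then has degree zero on $C_\eta$, which proves the claim.

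Since $\Cl(M_\eta)$ is torsion-free, $K_M+H$ is linearly equivalent to a Weil divisor $V$ supported on $M_k$. After adding a multiple of $M_k$, we may assume that $V$ is effective and does not contain all of $M_k$. Suppose that $V\ne0$. Every component of $M_k$ passes through $x_\tau$, and $\widehat\cO_{M,x_\tau}$ is a domain. So $M_k$ is connected in codimension one, by Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}.

We can thus find a component $D$ that is not contained in $V$ but is adjacent to a component of $V$. The divisor $V$ is Cartier along $U$. Its restriction to $D\cap U$ is nonzero and effective, and it is principal by Corollary \ref{cor.nodes}. This is impossible, because $D$ is normal and projective and $D\setminus U$ has codimension at least two. Therefore $V=0$ and $K_M\sim-H$.

(b) Let $\cL$ be as in the last assertion of Lemma \ref{lem.weights}. By Lemma \ref{lem.lift}, its lift is trivial on $M_\eta$. So $\cL_M\cong\cO_M(\Theta)$ for a Cartier divisor $\Theta$ supported on $M_k$.

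Let $D_\lambda$ and $D_{\lambda'}$ be adjacent, and choose $w$ of length $d-1$ with $X_w\subseteq D_\lambda\cap D_{\lambda'}$. Suppose that $\Theta$ has the same multiplicity $m$ along both components. By Lemma \ref{lem.two}, no other component passes through $x_w$. Hence the support of $\Theta-mM_k$ contains neither $x_w$ nor $x_{t^\lambda}$.

This divisor is $S$-stable. Its canonical rational section is therefore invariant for a suitable linearization of $\cL_M$, and it generates the fibers at both points. We get $\wt_\cL(w)=\wt_\cL(t^\lambda)$. Since $\bar w$ is a reflection, this contradicts the choice of $\cL$.

In general, (M3) writes $M$ as the product over $\cO$ of the models $M_j$ of the simple factors, and factors of relative dimension zero may be dropped. The locus where $M$ is smooth over $\cO$ has a complement of codimension at least two. So $K_M$ is the sum of the pullbacks of the $K_{M_j}$, which gives (a). Two adjacent components of $M_k$ differ in exactly one factor, where they are adjacent. So the sum of the pullbacks of the divisors $\Theta_j$ satisfies (b).
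\end{proof}

\begin{example}
Let $G=\mathrm{GL}_n$ and $\mu=(1^r,0^{n-r})$. Then $M$ parametrizes compatible subbundles $\mathcal F_i$ of rank $r$ in a complete periodic lattice chain \cite{Gor}. The components $D_J$ of $M_k$ are indexed by the subsets $J\subseteq\{1,\dots,n\}$ with $r$ elements. The determinant of $\mathcal F_{i-1}\to\mathcal F_i$ defines the Cartier divisor $\Theta_i=\sum_{J\ni i}D_J$, and one can take $\Theta=\sum_i2^i\Theta_i$.
\end{example}

\section{Application to local models and Shimura varieties}\label{sec.main}

We can now prove the results stated in the introduction.

\begin{theorem}\label{thm.iwahori}
Let $M$ be an Iwahori local model as in Setting \ref{set.main}, and let $0\le c<1$ be rational. Then $(M,cM_k)$ is globally $+$-regular, and its completion at every point of $M_k$ is BCM-regular. Furthermore, $M$ is Gorenstein and canonical, $-K_M$ is ample, and $(M,M_k)$ is log canonical.
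\end{theorem}

\begin{proof}
The case $d=0$ is trivial, so assume $d\ge1$. Condition (i) of Theorem \ref{thm.criterion} holds by Lemma \ref{lem.schubert} and Corollary \ref{cor.nodes}. The remaining hypotheses hold by Proposition \ref{prop.key}. This proves the first assertion.

Every closed point of $M$ lies in $M_k$, and the local rings there are splinters. So $M$ is Cohen--Macaulay, and it is Gorenstein because $K_M$ is Cartier. BCM-regularity implies that $(M,cM_k)$ is KLT. Taking $c=0$ and using that the discrepancies of $M$ are integers, we see that $M$ is canonical. Letting $c$ tend to $1$ shows that $(M,M_k)$ is log canonical.
\end{proof}

\begin{theorem}\label{thm.main}
Let $(G,\cG,\mu)$ be as in the introduction, with $G$ satisfying $(\ast)$. Let $E'$ be a finite extension of $E$ or of $\breve E$, with uniformizer $\varpi$, and put $X=M_{\cG,\mu}\otimes_{\cO_E}\cO_{E'}$. Then $(X,c\Div\varpi)$ is globally $+$-regular for every rational $0\le c<1$. All local rings of $X$ are splinters and are pseudo-rational.
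\end{theorem}

\begin{proof}
Suppose first that $E'$ is finite over $\breve E$. The group $\cG$ corresponds to a facet in the closure of some alcove. By (M3), there is a projective birational morphism $\pi\colon M\to X$ from an Iwahori local model, and $\pi_*\cO_M=\cO_X$.

Let $f\colon Y\to X$ be a cover as in Definition \ref{def.plus}, and let $g\colon Y'\to M$ be the normalization of $M$ in the function field of $Y$. Then $Y'$ maps to $Y$. By Theorem \ref{thm.iwahori}, there is a map $g_*\cO_{Y'}\to\cO_M$ that sends $\varpi^c$ to $1$. The composite
\[
f_*\cO_Y\to\pi_*g_*\cO_{Y'}\to\pi_*\cO_M=\cO_X
\]
is the required splitting.

Now let $E'$ be finite over $E$. We must show that the map $\Hom(f_*\cO_Y,\cO_X)\to\cO_{E'}$ given by evaluation at $\varpi^c$ is onto. This can be checked after the faithfully flat extension $\cO_{E'}\to\cO_{\breve E'}$, which preserves the uniformizer. There it follows from the first case, applied to the normalization of a component of the base change of $Y$ that dominates the base change of $X$.

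Consequently, all local rings of $X$ are splinters. Those of residue characteristic $p$ are pseudo-rational, as recalled in Section \ref{sec.background}. The others are local rings of a Schubert variety in characteristic zero, which has rational singularities.
\end{proof}

\begin{corollary}\label{cor.shimura}
Let $\mathcal S$ be a scheme of finite type over $\cO_E$ with smooth generic fiber. Suppose that the completed strict henselization of $\mathcal S$ at each closed point of its special fiber is isomorphic to the completed local ring of $M_{\cG,\mu}\otimes\cO_{\breve E}$ at some closed point. Then all local rings of $\mathcal S$ are splinters and are pseudo-rational. If $\cG$ is an Iwahori model, then $\mathcal S$ is Gorenstein and canonical.

In particular, these conclusions hold for the parahoric integral models of Shimura varieties of abelian type at primes $p>2$ constructed in \cite{KP,KPZ}.
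\end{corollary}

\begin{proof}
The completion of an excellent local splinter is a splinter \cite{DT}. The splinter property also descends along faithfully flat maps and passes to localizations. By Theorem \ref{thm.main}, the local rings of $\mathcal S$ at points of characteristic $p$ are therefore splinters, and so they are pseudo-rational. The remaining local rings are regular.

At Iwahori level, $\mathcal S$ is Gorenstein by Theorem \ref{thm.iwahori}, and a Gorenstein pseudo-rational scheme is canonical. The integral models of \cite{KP,KPZ} satisfy the hypothesis by the main results of those papers.
\end{proof}

\begin{remark}
We have not treated odd unitary groups that are wildly ramified at $p=2$, which also lie outside the construction of \cite{FHLR}. Hypothesis $(\ast)$ enters our proofs only through properties (F1)--(F3) and (M1)--(M3). The theorems thus apply to any model for such a group that has these properties, see \cite{GL,CL} for results in this direction.
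\end{remark}

\begin{thebibliography}{MSTWW}

\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c{c}o and T.~Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[Bha]{Bha} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP$^+$23]{BMP23} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023).

\bibitem[BMP$^+$24]{BMP24} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, \emph{Perfectoid pure singularities}, arXiv:2409.17965.

\bibitem[Cas]{Cas} R.~Cass, \emph{Perverse $\mathbb F_p$-sheaves on the affine Grassmannian}, J. Reine Angew. Math. \textbf{785} (2022).

\bibitem[CL]{CL} R.~Cass and J.~Louren\c{c}o, \emph{Mod $p$ sheaves on Witt flags}, preprint.

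\bibitem[DT]{DT} R.~Datta and K.~Tucker, \emph{On some permanence properties of (derived) splinters}, Michigan Math. J. \textbf{73} (2023).

\bibitem[FHLR]{FHLR} N.~Fakhruddin, T.~Haines, J.~Louren\c{c}o and T.~Richarz, \emph{Singularities of local models}, Math. Ann. (2025), arXiv:2208.12072.

\bibitem[GL]{GL} I.~Gleason and J.~Louren\c{c}o, \emph{Tubular neighborhoods of local models}, Duke Math. J. \textbf{173} (2024).

\bibitem[G\"or]{Gor} U.~G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. \textbf{321} (2001).

\bibitem[HR]{HR} T.~Haines and T.~Richarz, \emph{Normality and Cohen--Macaulayness of parahoric local models}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[HSY]{HSY} X.~He, F.~Schremmer and Q.~Yu, \emph{Cohen--Macaulayness of local models via shellability of the admissible set}, preprint.

\bibitem[KP]{KP} M.~Kisin and G.~Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES \textbf{128} (2018).

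\bibitem[KPZ]{KPZ} M.~Kisin, G.~Pappas and R.~Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, preprint.

\bibitem[LRT]{LRT} N.~Lauritzen, U.~Raben-Pedersen and J.~F.~Thomsen, \emph{Global $F$-regularity of Schubert varieties with applications to $\mathcal D$-modules}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[Lev]{Lev} B.~Levin, \emph{Local models for Weil-restricted groups}, Compos. Math. \textbf{152} (2016).

\bibitem[MS]{MS} L.~Ma and K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. \textbf{170} (2021).

\bibitem[MSTWW]{MSTWW} L.~Ma, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, \emph{An analogue of adjoint ideals and PLT singularities in mixed characteristic}, J. Algebraic Geom. \textbf{31} (2022).

\bibitem[MR]{MR} V.~B.~Mehta and A.~Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. \textbf{122} (1985).

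\bibitem[PR1]{PR} G.~Pappas and M.~Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. \textbf{219} (2008).

\bibitem[PR2]{PR2} G.~Pappas and M.~Rapoport, \emph{Toric schemes and integral models for Shimura varieties with $\Gamma_1(p)$-type level}, preprint.

\bibitem[PZ]{PZ} G.~Pappas and X.~Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. \textbf{194} (2013).

\bibitem[Ram]{Ram} A.~Ramanathan, \emph{Schubert varieties are arithmetically Cohen--Macaulay}, Invent. Math. \textbf{80} (1985).

\bibitem[SS]{SS} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010).

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Zhu]{Zhu} X.~Zhu, \emph{On the coherence conjecture of Pappas and Rapoport}, Ann. of Math. \textbf{180} (2014).

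\end{thebibliography}

\end{document}
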